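# A uniform Tits alternative for Out(F_n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$ there is an $N$ such that any subset of $\mathrm{Out}(F_n)$ either generates a virtually abelian group or has two words of length at most $N$ that freely generate a free group. Hence the finitely generated subgroups that are not virtually abelian have exponential growth rate bounded below in terms of $n$ alone. This answers a question of Kropholler, Lyman and Ng.

## 1. Introduction

A *free pair* is a pair of elements that freely generate a free group of rank two.

**Theorem A.** For every $n\ge2$ there is $N=N(n)$ with the following property. If a subset $S$ of $\mathrm{Out}(F_n)$ or of $\mathrm{Aut}(F_n)$ generates a group that is not virtually abelian, then two words of length at most $N$ in $S\cup S^{-1}$ form a free pair.

The standard estimates for free groups give the following consequence.

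**Corollary B.** If moreover $S$ is finite, then $\langle S\rangle$ has exponential growth rate at least $3^{1/N}$ with respect to $S$. For every finite nonempty $A\subset\langle S\rangle$, some $s\in S$ satisfies $|sA\setminus A|\ge |A|/(2N)$.

### Previous results

Bestvina, Feighn and Handel proved the Tits alternative for $\mathrm{Out}(F_n)$, with no bound on word length [BFH1, BFH2].

For linear groups, uniform versions are due to Eskin–Mozes–Oh [EMO], Breuillard–Gelander [BG] and Breuillard [Br]. They cover the subgroups of $\mathrm{Out}(F_n)$ whose image in $GL_n(\mathbb Z)$ is not virtually solvable, such as the whole group [AAS]. However, $\mathrm{Out}(F_n)$ is not linear for $n\ge4$ [FP].

Mangahas [Ma] proved the analogue of Theorem A for mapping class groups, and Bering [Be] proved it for linearly growing subgroups of $\mathrm{Out}(F_n)$. Kropholler, Lyman and Ng asked whether every finitely generated subgroup of $\mathrm{Out}(F_n)$ has a uniformly short free pair or satisfies a fixed law [KLN, Question 1.3]. By Theorem A and (Q3) below, the answer is yes, with the law $[x^p,y^p]=1$ for $p=|GL_n(\mathbb Z/3)|$.

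To my knowledge, uniform exponential growth of all finitely generated subgroups that are not virtually abelian was open even with a constant depending on the subgroup. Sauer and Schesler [SS] showed that acylindrical hyperbolicity does not imply uniform exponential growth. Their results also show that $N$ must depend on $n$. Our proof gives no explicit value of $N$.

### Method

We use the strategy by which Detcherry and Kalfagianni [DK] proved Ivanov's finite-index Frattini conjecture. It has three steps.

1. A theorem about matrix groups forces a derived subgroup to be small in every member of a family of representations.
2. A detection theorem, in their case [De], shows that elements deep in the Torelli group are large in some member of the family.
3. The action on homology, and the fact that solvable subgroups are virtually abelian, deal with what remains.

They use unitary quantum representations, and "small" means finite. We use representations of dimension at most $n$ over valued division rings, and "small" means bounded. The three steps are carried out in §2, §§3–4 and §5.

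Our representations are a form of Fox calculus. Hadari [Ha] used Fox calculus and the heights of train track paths in covers to detect homological eigenvalues. Other borrowed ideas are credited where they occur.

### Notation and quoted results

Put $F=F_n$. Let $\mathcal I_n$ and $\mathcal I_n(3)$ be the kernels of the maps from $\mathrm{Out}(F)$ to $GL_n(\mathbb Z)$ and to $GL_n(\mathbb Z/3)$.

A *free factor system* is a set of conjugacy classes $\mathcal F=\{[A_1],\dots,[A_k]\}$ with $F=A_1*\dots*A_k*F_r$ and $A_i\neq1$. It is *proper* if $\mathcal F\ne\{[F]\}$, and *sporadic* if $(k,r)$ is $(2,0)$ or $(1,1)$. These systems are ordered by inclusion up to conjugacy, and chains have at most $2n$ terms. An outer automorphism preserving $\mathcal F$ is *fully irreducible relative to* $\mathcal F$ if no positive power preserves a strictly larger proper system.

* **(Q1)** [Br] A finite subset of $GL_n(\mathbb C)$ that generates a group which is not virtually solvable has a free pair of words of length bounded in terms of $n$.
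* **(Q2)** Solvable subgroups of $\mathrm{Out}(F)$ are virtually abelian [BFH2]. Free abelian subgroups have rank at most $2n-3$ [CV].
* **(Q3)** [Gue] In $\mathcal I_n(3)$, the equation $x^m=y^m$ with $m\neq0$ implies $x=y$. Hence this group is torsion-free, and two of its elements commute if nonzero powers of them do.
* **(Q4)** [HM, Introduction, Theorem I] Let $H\le\mathcal I_n(3)$ be finitely generated, and let $\mathcal F$ be a maximal $H$-invariant proper free factor system. If $\mathcal F$ is not sporadic, then $H$ contains an element that is fully irreducible relative to $\mathcal F$.

The train track theory we need is stated in §3.

Let $\Phi$ be the free group on $\alpha,\beta$, and put $q=n!$. For a group $G$, let $G^q$ be the subgroup generated by $q$-th powers. Define normal subgroups by
$$G^{[0]}=G,\qquad G^{[j+1]}=\big[(G^{[j]})^q,(G^{[j]})^q\big].$$
Every finite subset of $G^{[j+1]}$ lies in $H^{[j]}$ for some finitely generated $H\le G^{[1]}$. Every subgroup of index at most $n$ in $G$ contains $G^q$.

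## 2. Matrix groups over valued division rings

A *valued division ring* is a division ring $D$ with a multiplicative ultrametric absolute value. It is *full* if $|D^\times|=\mathbb R_{>0}$. Matrices act on the left on the right vector space $D^d$. Vectors and matrices carry the maximum norm.

Gaussian elimination with largest pivots writes any square matrix as $A=BA'B'$, where $B,B'$ are isometries and $A'$ is diagonal. The absolute values of the diagonal entries, in decreasing order, are the singular values
$$\sigma_j(A)=\min\{\|A-R\|:\operatorname{rank}R<j\}.$$
We put $\sigma_{d+1}=0$. For all matrices $B,B'$ we have $\sigma_j(BAB')\le\|B\|\sigma_j(A)\|B'\|$.

The product $\Delta(A)=\sigma_1(A)\cdots\sigma_d(A)$ is the absolute value of the Dieudonné determinant, so it is multiplicative. If $\Delta(A)=1$, then $\|A\|\ge1$. If $\|A\|<1$, then $\Delta(1+A)=1$.

Let $\rho:G\to GL_d(D)$ be a representation.

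* A pair $x,y\in G$ is *Schottky* if $\langle\rho(w(x,y))\rangle$ is unbounded for every nontrivial reduced word $w$.
* A finitely generated subgroup is *subexponential* if the maximum of $\log\|\rho(g)\|$ over its ball of radius $m$ is $o(m)$.

Both notions are unchanged by conjugating $\rho$ or by raising the absolute value to a positive power. The second passes to finitely generated subgroups.

**Theorem 2.1.** For every finite $W\subset\Phi^{[n]}$ there is $N(n,W)$ with the following property. Let $D$ be a full valued division ring, let $d\le n$, and let $\rho:\Phi\to GL_d(D)$. Then either there is a Schottky pair of words of length at most $N(n,W)$, or $\langle W\rangle$ is subexponential.

### 2.1 Ping-pong

**Lemma 2.2.** Let $x,y\in GL_d(D)$, let $1\le k\le d$, and let $0<\epsilon<1<\epsilon\kappa$. Suppose that for all letters $s,t\in\{x^{\pm1},y^{\pm1}\}$ for which the word $ts$ is reduced,
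$$\|s\|<\kappa,\qquad \sigma_{k+1}(s)<\epsilon^2\kappa,\qquad \sigma_k(ts)>\epsilon\kappa^2 .$$
Then $(x,y)$ is Schottky.

*Proof.* Write $s=s_0+s_1$ with $\operatorname{rank}s_0\le k$ and $\|s_1\|<\epsilon^2\kappa$. Then $\|s_0\|<\kappa$, and $\sigma_k(t_0s_0)>\epsilon\kappa^2$ whenever $ts$ is reduced.

Let $0\ne v\in\operatorname{im}s_0$. Choose a row $\varphi$ with $\varphi v=1$ and $\|\varphi\|=1/\|v\|$. The matrix $(t_0-t_0v\varphi)s_0$ has rank less than $k$, so $\|t_0v\varphi s_0\|>\epsilon\kappa^2$. Hence $\|t_0v\|>\epsilon\kappa\|v\|$.

Consider the nonempty cones
$$C_s=\{v+v':v\in\operatorname{im}s_0,\ \|v'\|<\epsilon\|v\|\}.$$
For $z\in C_s$ we get $\|t_0z\|>\epsilon\kappa\|z\|$ and $\|t_1z\|<\epsilon^2\kappa\|z\|$. Thus $tz\in C_t$ and $\|tz\|>\epsilon\kappa\|z\|$. A reduced word of length $m$ therefore has norm at least $(\epsilon\kappa)^m$. ∎

### 2.2 Ultralimits

Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. "Almost all $i$", and limits and bounds in $i$, refer to $\omega$.

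Let $D_i$ be full valued division rings. The bounded sequences modulo the null sequences form a full valued division ring $D_\omega$. A bounded sequence of matrices has a limit over $D_\omega$. By the diagonal decomposition, its singular values converge to those of the limit. In particular, a change of basis over $D_\omega$ lifts to changes of basis over the $D_i$ that are bounded and have bounded inverses.

A representation is *strongly irreducible* if it is irreducible on every subgroup of finite index.

**Lemma 2.3.** Let $\rho_U$ be finitely many strongly irreducible representations over $D_\omega$ of a finitely generated group $G$. Write $\|g\|_U=\|\rho_U(g)\|$. There are a finite set $C\subset G$ and $\theta>0$ such that, for all $g,h\in G$, some $c\in C$ satisfies
$$\|g^{e_1}c^{e_2}h^{e_3}\|_U\ge\theta\,\|g^{e_1}\|_U\|h^{e_3}\|_U$$
for all $U$ and all $e_1,e_2,e_3\in\{\pm1\}$.

We call $c$ a *connector* for $(g,h)$.

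*Proof.* We begin with Furstenberg's argument [Fu]. Let $\mu$ be the uniform measure on a finite symmetric generating set, and put
$$\nu(A)=\lim_{m\to\omega}\frac1m\sum_{j<m}\mu^{*j}(A).$$
This is a finitely additive probability measure on $G$. It is stationary and invariant under inversion.

Fix $U$ and a nonzero vector $v$. For a subspace $V$ put $p(V)=\nu\{g:\rho_U(g)v\in V\}$. Let $r$ be the least dimension of a subspace with $p>0$. The values of $p$ on distinct $r$-dimensional subspaces sum to at most $1$. So $p$ attains a maximum among these subspaces, and does so on finitely many of them. By stationarity this finite set is $G$-invariant. Strong irreducibility now shows that $p$ vanishes on all proper subspaces.

A *datum* $\tau$ consists of two nonzero rows and two nonzero columns for each $U$. Let $m(\tau,c)$ be the minimum of $|\varphi\rho_U(c^{\pm1})v|$ over all $U$, both signs, and the chosen rows $\varphi$ and columns $v$. We have shown that every $\tau$ has some $c$ with $m(\tau,c)>0$.

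We claim that there are a finite $C$ and $\theta>0$ such that $\max_{c\in C}m(\tau,c)\ge\theta$ for every datum of unit vectors. Suppose not, and enumerate $G=\{c_1,c_2,\dots\}$. For each $j$ choose a datum $\tau_j$ of unit vectors with $m(\tau_j,c_k)<1/j$ for $k\le j$. Represent all vectors and matrices by sequences over the $D_i$. Let $j(i)$ be the largest $j\le i$ for which the $i$-th term of $\tau_j$ satisfies these inequalities and has all norms in $(1/2,2)$. Then $j(i)\to\infty$. The $i$-th terms of the $\tau_{j(i)}$ define a datum $\tau$ with $m(\tau,c)=0$ for all $c$, a contradiction.

Apply the claim to rows of maximal norm of $\rho_U(g^{\pm1})$ and columns of maximal norm of $\rho_U(h^{\pm1})$, rescaled to norm one. ∎

The next proof uses the minimal rank idea from the theory of proximal semigroups [AMS].

**Proposition 2.4.** Let $G$ be finitely generated, let $d\le n$, and let $\rho_i:G\to GL_d(D_i)$ have a limit $\rho_\omega$ with unbounded image. Suppose that $\rho_\omega$ is a direct sum of representations, each of which has $\Delta\equiv1$ and is irreducible on every subgroup of index at most $n$. Then some pair in $G$ is Schottky for almost all $\rho_i$.

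*Proof.* Choose a normal subgroup $G_0$ of finite index that maximizes the composition length of $\rho_\omega|_{G_0}$. By Clifford's theorem, each given summand is semisimple under $G_0$, and $G$ permutes its isotypic components. There are at most $n$ such components, so the hypothesis forces there to be only one.

The simple constituents therefore have $\Delta\equiv1$. They are strongly irreducible by maximality. Replace $G$ by $G_0$, and change basis so that $\rho_\omega$ is the block sum of these constituents $\rho_U$.

Let $k_U$ be the largest $k$ with
$$\inf_{g\in G}\ \sigma_k(g)_U/\|g\|_U>0 .$$
We now work with sequences in $G$, whose index is unrelated to $i$ and is suppressed. The symbols $O$, $o$ and $\asymp$ refer to this index.

For each $U$ there is a sequence along which $\sigma_{k_U+1}(\cdot)_U=o(\|\cdot\|_U)$. There is also a sequence whose norm tends to infinity. Multiply all these sequences together, inserting a connector at each multiplication, and call the product $g$. In each block, the norm of $g$ is comparable to the product of the norms of the factors, and these norms are all at least $1$. Hence
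$$\sigma_{k_U+1}(g)_U=o(\|g\|_U)\quad\text{for every }U.$$
Putting $\kappa_U=\|g\|_U\|g^{-1}\|_U$, we also have $\kappa:=\max_U\kappa_U\to\infty$.

Define
$$z=gcg^{-1},\qquad x=zc',\qquad y=c''x(c'')^{-1},$$
where $c,c',c''$ are connectors for $(g,g)$, $(z,z)$ and $(x,x)$ respectively. For letters $s,t\in\{x^{\pm1},y^{\pm1}\}$ with $ts$ reduced, we obtain
$$\|s\|_U\asymp\kappa_U,\qquad \sigma_{k_U+1}(s)_U=o(\kappa_U),\qquad \sigma_{k_U}(ts)_U\asymp\|ts\|_U\asymp\kappa_U^2 .$$

Pass to a subsequence on which each $\kappa_U$ is either $\asymp\kappa$ or $o(\kappa)$. Let $k$ be the sum of the $k_U$ over blocks of the first kind. In $\rho_\omega$ we then have
$$\|s\|=O(\kappa),\qquad\sigma_{k+1}(s)=o(\kappa),\qquad\sigma_k(ts)\asymp\kappa^2 .$$
A sufficiently late term $(x,y)$ satisfies the inequalities of Lemma 2.2, for a constant multiple of $\kappa$ and a small fixed $\epsilon$. These inequalities are strict and finite in number, so they hold for almost all $\rho_i$. ∎

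### 2.3 Induction on scales

Fix a finite symmetric generating set $S$ of $G$ and a partition $\pi$ of $\{1,\dots,d\}$. For $\ell,M>0$, call $\rho$ *$(\pi,\ell,M)$-adapted* if, for every $s\in S$:

* $\|\rho(s)\|\le e^\ell$;
* the entries of $\rho(s)$ outside the diagonal blocks have absolute value at most $e^{-M\ell}$;
* every diagonal block of $\rho(s)$ has $\Delta=1$.

**Proposition 2.5.** Let $d\le n$, and let $\pi$ have $r$ parts. Suppose that almost all $\rho_i:G\to GL_d(D_i)$ are $(\pi,\ell_i,M_i)$-adapted, where $M_i\to\infty$. Suppose also that no pair in $G$ is Schottky for almost all $\rho_i$. Then each finitely generated subgroup of $G^{[d-r]}$ is subexponential for almost all $\rho_i$.

*Proof.* We use downward induction on $r$. If $r=d$, all generators have norm at most $1$, and we are done.

Let $r<d$. We may assume that, for almost all $i$, the group $G$ is not subexponential for $\rho_i$. Then the numbers $\ell$ for which some conjugate of $\rho_i$ is $(\pi,\ell,M_i)$-adapted have positive infimum. Conjugate so that $\ell_i$ is less than twice this infimum. Rescale the absolute value of $D_i$ so that $\ell_i=1$. The limit $\rho_\omega$ exists and is block diagonal, and each block has $\Delta\equiv1$.

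*The limit is unbounded.* Otherwise each block has the invariant ultrametric norm $\|v\|'=\sup_g\|\rho_\omega(g)v\|$, which is equivalent to the maximum norm. Choose a basis of $\|\cdot\|'$-unit vectors $b_j$, each at distance nearly $1$ from the span of its predecessors. This gives
$$e^{-1/5}\max_j|\lambda_j|\le\Big\|\sum_j b_j\lambda_j\Big\|'\le\max_j|\lambda_j| .$$
In this basis all $\rho_\omega(s)$ have norm at most $e^{1/5}$. Lift the change of basis block by block. Almost all the resulting conjugates of $\rho_i$ have generators of norm at most $e^{1/4}$, with off-block entries of size $O(e^{-M_i})$. They are thus $(\pi,1/4,M_i)$-adapted, contrary to the choice of $\ell_i$.

*Refining the partition.* By Proposition 2.4, some subgroup $G_1$ of index at most $n$ preserves a proper nonzero subspace of some block. After a bounded block diagonal conjugation, this subspace is spanned by a set $I$ of coordinates. Let $\pi'$ be obtained from $\pi$ by splitting off $I$.

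Consider a finite symmetric generating set of $G_1$, and the entries of its matrices outside the diagonal blocks of $\pi'$. Those in rows belonging to $I$ are bounded. The others have absolute value at most some $\theta_i>0$ with $\theta_i\to0$. Conjugate by a diagonal matrix whose entries have absolute value $\theta_i^{1/2}$ on $I$ and $1$ elsewhere. Now, for every $g\in G_1$, the sequence $\rho_i(g)$ is bounded and its entries outside the diagonal blocks of $\pi'$ tend to zero.

Let $\rho_i^J(g)$ be the diagonal block corresponding to $J\in\pi'$. These blocks have bounded inverses. So for fixed $g,g'\in G_1$,
$$\rho_i^J(gg')=\rho_i^J(g)\rho_i^J(g')(1+o(1)).$$
The last factor has $\Delta$ exactly equal to $1$ for almost all $i$. Therefore $g\mapsto(\Delta(\rho^J_i(g)))_i$ is a homomorphism from $G_1$ to the abelian group of positive sequences modulo equality almost everywhere. It is trivial on $[G_1,G_1]$, which contains $G^{[1]}$.

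Thus, for any finitely generated $H\le G^{[1]}$, almost all $\rho_i|_H$ are $(\pi',\ell,M_i')$-adapted, with $\ell$ constant and $M'_i\to\infty$. A given finitely generated subgroup of $G^{[d-r]}$ lies in $H^{[d-r-1]}$ for some such $H$. The induction hypothesis applies. ∎

*Proof of Theorem 2.1.* If the theorem fails, choose $\rho_i$ with no Schottky pair of length at most $i$, and for which $\langle W\rangle$ is not subexponential. We may assume that $d$ is constant. Choose a finitely generated $G\le\Phi^{[1]}$ with $W\subset G^{[d-1]}$.

Since $G\le[\Phi,\Phi]$, we have $\Delta\circ\rho_i\equiv1$ on $G$. So $\rho_i|_G$ is adapted to the partition with one part, with $M_i=i$ and $\ell_i$ large. Proposition 2.5 gives a contradiction. ∎

**Lemma 2.6.** If $|D^\times|\subset e^{\mathbb Z}$, then every subexponential subgroup $G\le GL_d(D)$ is bounded.

*Proof.* Fix $0<\epsilon<1/d$, and let $|g|$ denote word length. The ultrametric norm $\|v\|'=\sup_{g}e^{-\epsilon|g|}\|gv\|$ is equivalent to the maximum norm. Generators and their inverses increase it by a factor of at most $e^\epsilon$.

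Vectors whose values $\log\|v\|'$ are distinct modulo $\mathbb Z$ are linearly independent. So these values avoid some interval $(t,t+1/d)$. The ball $\{\|v\|'\le e^t\}$ is then $G$-invariant. ∎

## 3. Train tracks

Let $n\ge3$. Let $\mathcal F$ be a proper non-sporadic free factor system, and take an outer automorphism that is fully irreducible relative to $\mathcal F$. After replacing it by a positive power, we have the following structure.

There is a simplicial $F$-tree $T$ with finitely many orbits of edges and trivial edge stabilizers. Its nontrivial vertex stabilizers are the conjugates of the factors in $\mathcal F$. Each representative $h\in\mathrm{Aut}(F)$ has a map $f:T\to T$ that takes vertices to vertices and satisfies $f(gp)=h(g)f(p)$. The maps for different representatives differ by elements of $F$. Moreover:

* **(T1)** For every edge $e$, all the paths $f^m(e)$ are reduced, and $f(e)$ contains at least two edges from every orbit.
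* **(T2)** There is $c_0\in F$ such that, if $c\in F$ is hyperbolic in $T$ and is not conjugate to a power of $c_0$, then the translation length of $h^m(c)$ tends to infinity as $m\to+\infty$.

To obtain this structure, represent a rotationless power by a completely split relative train track map on a graph $\Gamma$ whose filtration realizes $\mathcal F$ [FH, Theorem 4.28]. By full irreducibility, the union $\Gamma'$ of all strata but the top one also realizes $\mathcal F$. Since $\mathcal F$ is not sporadic, the top stratum is exponentially growing, and its transition matrix is aperiodic. Collapsing the lifts of $\Gamma'$ in the universal cover gives $T$. A further power gives (T1).

By [HM, Part III, Theorem F and the remark "The case of a top stratum" in §1.1], the conjugacy classes not weakly attracted to the top lamination are those carried by $\mathcal F$ and, in the geometric case, the powers of one closed Nielsen path. This gives (T2).

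We define a set $X$ of vertices on which all automorphisms $\phi$ preserving $\mathcal F$ act.

* If $\mathcal F\neq\emptyset$, let $X$ be the set of vertices with nontrivial stabilizer. The action is given by $\mathrm{Stab}(\phi x)=\phi(\mathrm{Stab}\,x)$. Then $f$ agrees with $h$ on $X$.
* If $\mathcal F=\emptyset$, let $X=Fx_0$ be the orbit of a vertex, with $\phi(gx_0)=\phi(g)x_0$.

In both cases $\phi(gx)=\phi(g)\phi(x)$.

An *$m$-tile* is a segment $f^m(e)$, where $e$ is an edge and $m\ge0$. The set of $m$-tiles is $F$-invariant and does not depend on the representative $h$. By (T1), every $(m+1)$-tile contains a translate of every $m$-tile.

**Lemma 3.1.** If $\mathcal F\ne\emptyset$, then for all distinct $x,y\in X$ and all $m$, the segment $[h^Mx,h^My]$ contains an $m$-tile for all large $M$. If $\mathcal F=\emptyset$, this holds for some pair $x,y$.

*Proof.* Suppose that $\mathcal F\neq\emptyset$. Choose nontrivial elements $c_x$ and $c_y$ fixing $x$ and $y$. The elements $c_x^jc_y$, for $j\ge1$, all have translation length $2\operatorname{dist}(x,y)$ in $T$. They represent infinitely many conjugacy classes, since their cyclic word lengths in $F$ are unbounded. So one of them is not conjugate to a power of $c_0$. By (T2), $\operatorname{dist}(h^Mx,h^My)\to\infty$.

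The segment $[h^Mx,h^My]$ is covered by $\operatorname{dist}(x,y)$ many $M$-tiles. It therefore contains a long subsegment of one of them, and hence an $m$-tile.

If $\mathcal F=\emptyset$, choose $c$ as in (T2). The same argument shows that, for large $M$, a fundamental segment of the axis of $h^M(c)$ contains a long subsegment of an $M$-tile. The segment $[x_0,h^M(c)x_0]$ contains a translate of at least half of this subsegment. Take $x=x_0$ and $y=cx_0$. ∎

Consider the equivalence relation on edges generated by lying in a common tile. The union of an equivalence class is a subtree, which we call a *plaque*. The map $f$ sends each plaque into a plaque. By (T1), $F$ acts transitively on plaques.

A plaque $P$ is unbounded and has finitely many $\mathrm{Stab}(P)$-orbits of edges. Hence $\mathrm{Stab}(P)$ fixes no point of $T$.

The next lemma is a relative form of the connectivity of Whitehead graphs [BFH3]. Its proof uses the skeleton of a transverse covering [Gui].

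**Lemma 3.2.** Let $v$ be a vertex of a plaque $P$. If $v$ lies in a second plaque or has nontrivial stabilizer, then $\mathrm{Stab}(P)\cap\mathrm{Stab}(v)\ne1$.

*Proof.* Let $\Sigma$ be the bipartite tree that joins each plaque to its vertices. Collapse all edges of $\Sigma$ with nontrivial stabilizer, obtaining a tree $\Sigma'$. The nontrivial vertex stabilizers of $\Sigma'$ form a free factor system $\mathcal F'$. This system contains $\mathcal F$ and carries $\mathrm{Stab}(P)$, so it is strictly larger than $\mathcal F$.

The map $f$ induces an $h$-equivariant simplicial map of $\Sigma$. It takes edges with nontrivial stabilizer to such edges. Hence $h\mathcal F'$ is contained in $\mathcal F'$, and equality holds because chains are finite. Full irreducibility gives $\mathcal F'=\{[F]\}$.

So $F$ fixes a vertex of $\Sigma'$. Every plaque maps to this vertex, because its stabilizer is nontrivial. Thus every edge of $\Sigma$ lying between two plaques has nontrivial stabilizer. Finally, if $P$ is the only plaque containing $v$, then $\mathrm{Stab}(v)\le\mathrm{Stab}(P)$. ∎

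Consequently, if $\mathcal F=\emptyset$, then $T$ is a single plaque. If $\mathcal F\neq\emptyset$, then distinct plaques meet only in $X$, and every plaque contains at least two points of $X$.

## 4. Detecting fully irreducible elements

For $a,b$ in a group and $W\subset\Phi$, write $W(a,b)=\{w(a,b):w\in W\}$.

**Theorem 4.1.** Let $n\ge3$, and let $W_0\subset\Phi^{[n]}$ be finite. There is $N_0=N_0(n,W_0)$ with the following property. Suppose that $a,b\in\mathcal I_n$ preserve a proper non-sporadic system $\mathcal F$, and that $\langle W_0(a,b)\rangle$ contains an element fully irreducible relative to $\mathcal F$. Then two words in $a,b$ of length at most $N_0$ form a free pair.

*Proof.* Put
$$W=W_0\cup\alpha^{-1}W_0\alpha\cup\beta^{-1}W_0\beta\subset\Phi^{[n]},$$
and let $N_0=N(n,W)$ be given by Theorem 2.1. Suppose that there is no free pair of this length. Choose $h\in\langle W_0\rangle$ whose image is fully irreducible relative to $\mathcal F$. Replace it by a power, and take $T$ and $X$ as in §3.

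**Step 0: an invariant subtree of maximal depth.** Refine the lower central series of $F$ to a series
$$F=K_0>K_1>\cdots,\qquad K_j/K_{j+1}\cong\mathbb Z,\qquad \bigcap_j K_j=1 .$$
Automorphisms acting trivially on $H_1(F)$ preserve each $K_j$ and act trivially on each quotient. In particular, they preserve the lexicographic bi-order of $F$ defined by this series.

A *sheet* is a subtree $Y\subset T$ that is a nonempty union of plaques, and whose distinct translates share no edge. Write $L=\mathrm{Stab}_F(Y)$ and $Z=X\cap Y$. An element of $F$ taking an edge of $Y$ into $Y$ belongs to $L$. So $L$ is transitive on the plaques of $Y$ and contains their stabilizers.

If $\mathcal F=\emptyset$, the only sheet is $T$. In all cases $L=\mathrm{Stab}_F(Z)$, since $|Z|\ge2$.

Call a sheet *invariant* if $a$ and $b$ have representatives in $\mathrm{Aut}(F)$ that preserve $Z$. The sheet $T$ is invariant. Plaque stabilizers are nontrivial and mutually conjugate, so there is a largest $j$ for which some invariant sheet has $L\le K_j$. Fix such a sheet and such representatives. They define actions of $\Phi$ on $F$, $L$, $X$ and $Z$. Let
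$$u:L\to K_j/K_{j+1}\cong\mathbb Z$$
be the projection. It is $\Phi$-invariant, and it is nonzero by the choice of $j$.

Choose a *height function* $\eta$ from the edges of $Y$ to $\mathbb Z$, with $\eta(le)=\eta(e)+u(l)$ for $l\in L$. Any two choices differ by a bounded function. For distinct $x,y\in Z$, let $\eta^+(x,y)$ and $\eta^-(x,y)$ be the maximum and minimum of $\eta$ on $[x,y]$.

**Step 1: bounded heights.** We claim:

**(1)** For all distinct $x,y\in Z$, the numbers $\eta^\pm(gx,gy)$ are bounded as $g$ ranges over $\langle W\rangle$.

**(2)** For each $g\in\Phi$, the supremum
$$\delta(g)=\sup_{x\neq y}\big(\eta^+(gx,gy)-\eta^+(x,y)\big)$$
is finite, and hence attained.

*The division ring.* The group $E=L\rtimes\Phi$ is bi-orderable, because $\Phi$ is bi-orderable and preserves a bi-order of $L$. Define a homomorphism $\hat u:E\times\mathbb R\to\mathbb R$ by $\hat u(lg,t)=u(l)+t$, for $l\in L$ and $g\in\Phi$. Bi-order $E\times\mathbb R$ first by decreasing $\hat u$, breaking ties by any bi-order.

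Let $D$ be the Malcev–Neumann division ring of series on $E\times\mathbb R$ with rational coefficients and well-ordered support. It is a full valued division ring for
$$|\lambda|=\max_{g\in\operatorname{supp}\lambda}e^{\hat u(g)} .$$
The series supported on $E$ form a division subring $D_0$ with $|D_0^\times|\subset e^{\mathbb Z}$.

*The representation.* Let $J$ be the $\mathbb ZE$-module of finite integer combinations of points of $Z$ with coefficient sum zero. Sending $y-x$ to the oriented segment $[x,y]$ gives an exact sequence of $\mathbb ZL$-modules
$$0\to J\to C_1(Y)\to\mathbb Z[\mathrm{Vert}(Y)\setminus Z]\to0 .$$
The last two modules are free, so the sequence splits.

Each edge of $T$, and each vertex outside $X$, lies in exactly one translate of $Y$. Hence the left vector space $V=D_0\otimes_{\mathbb ZL}J$ has dimension
$$d=b_1(T/F)-1+|X/F|\le n .$$
The formula $g(\lambda\otimes z)=\lambda g^{-1}\otimes gz$ defines a linear action of $\Phi$ on $V$. A basis gives a representation $\rho:\Phi\to GL_d(D_0^{\rm op})\le GL_d(D^{\rm op})$.

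Choose representatives $e_k$ for the $L$-orbits of edges of $Y$. Give $D_0\otimes_{\mathbb ZL} C_1(Y)$ the norm
$$\Big\|\sum_k\lambda_k\otimes e_k\Big\|=\max_k|\lambda_k|\exp\eta(e_k).$$
Its restriction to $V$ is equivalent to a maximum norm. The edges of a segment are distinct, so no cancellation occurs, and for $g\in\Phi$ we have
$$\|g(1\otimes(y-x))\|=\exp\eta^+(gx,gy).$$
This proves (2). Since the vectors $1\otimes(y-x)$ span $V$, it also shows that a subgroup of $\Phi$ is bounded under $\rho$ exactly when each function $g\mapsto\eta^+(gx,gy)$ is bounded above on it.

*A Schottky pair maps to a free pair in $\mathrm{Out}(F)$.* Such a pair freely generates a subgroup $\Psi\le\Phi$. Suppose that the kernel $\Psi_0$ of $\Psi\to\mathrm{Out}(F)$ is nontrivial. It is then nonabelian, so we may choose $1\ne w\in[\Psi_0,\Psi_0]$. Elements of $\Psi_0$ act on $F$ as conjugations by elements of $L$. Thus $w$ acts as conjugation by some $l\in L$ with $u(l)=0$.

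If $\mathcal F\neq\emptyset$, then $w$ acts on $Z$ as $l$ does, and so it preserves $\eta^+$. If $\mathcal F=\emptyset$, then $w^m(cx_0)=l^mcl^{-m}x_0$, and the heights on the segment from $x_0$ to this point are bounded independently of $m$. In either case $\langle\rho(w)\rangle$ is bounded, contrary to the Schottky property.

There is therefore no Schottky pair of length at most $N_0$. By Theorem 2.1 and Lemma 2.6, $\rho(\langle W\rangle)$ is bounded. This bounds $\eta^+$ from above. Replacing $(u,\eta)$ by $(-u,-\eta)$ bounds $\eta^-$ from below, and proves (1).

**Step 2: making heights constant on plaques.** Let $f$ be the map of $T$ associated with the automorphism defined by $h$. Then $f(Y)\subset Y$. This is clear if $\mathcal F=\emptyset$. Otherwise, each plaque of $Y$ maps into a plaque containing two points of $Z$, and such a plaque lies in $Y$.

By Lemma 3.1 and (1), there are $m$-tiles in $Y$, for every $m$, whose heights lie in one fixed interval. Every tile in $Y$ has an $L$-translate inside one of these. So the oscillation of $\eta$ on tiles in $Y$ is uniformly bounded.

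Form a finite directed graph whose vertices are the $L$-orbits of edges of $Y$. For each representative $e$ and each edge $e'\subset f(e)$, draw an arrow $[e]\to[e']$ of weight $\eta(e')-\eta(e)$. The weights do not depend on the representatives, because $u$ is $h$-invariant. Walks of length $m$ from $[e]$ correspond to edges of $f^m(e)$. By (T1), there is an arrow from every vertex to every vertex.

Let $\mu$ be the weight of a loop at some vertex. Bounded oscillation shows that walks of length $m$ from that vertex have weight $m\mu+O(1)$. Closed walks can be repeated, so every closed walk of length $m$ has weight exactly $m\mu$. The weight minus $\mu$ is thus a coboundary. After adding an integer to $\eta$ on each orbit, we have
$$\eta(e')=\eta(e)+\mu\quad\text{whenever }e'\subset f(e).$$
So $\eta$ is constant on every tile in $Y$, and therefore on every plaque of $Y$.

If $\mathcal F=\emptyset$, this contradicts $u\neq0$. From now on assume that $\mathcal F\neq\emptyset$. The heights on $[h^mx,h^my]\subset f^m([x,y])$ are $m\mu+O(1)$. So (1) gives $\mu=0$.

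For distinct $x,y\in Z$, cut $[x,y]$ into maximal segments $[x_k,x_{k+1}]$ of constant height. The cut points lie in $Z$. Each $[hx_k,hx_{k+1}]$ is nondegenerate and has the same constant height as $[x_k,x_{k+1}]$. Consecutive heights differ, so these segments concatenate without backtracking. Together with Lemma 3.1, this gives:

**(3)** The element $h$ preserves $\eta^\pm$. For any distinct $x,y\in Z$, any tile $\sigma\subset Y$ and all large $M$, the segment $[h^Mx,h^My]$ contains an $L$-translate of $\sigma$ at height $\eta^+(x,y)$.

**Step 3: every pair can realize the largest gain.** We claim:

**(4)** For $g\in\Phi$, distinct $x,y\in Z$ and all large $M$,
$$\eta^+(gh^Mx,gh^My)\ge\eta^+(x,y)+\delta(g).$$

Extend the action of $g$ on $X$ to a map $\gamma$ on the vertices of $T$ with $\gamma(cp)=g(c)\gamma(p)$ for $c\in F$. This map is Lipschitz, and the same construction for $g^{-1}$ gives a coarse inverse. So $\gamma$ is a quasi-isometry. For a segment $\sigma$, put
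$$R(\sigma)=\bigcap_{[p,p']\supset\sigma}[\gamma p,\gamma p'],$$
where $p,p'$ are vertices. The set $R(\sigma)$ increases with $\sigma$, and $R(c\sigma)=g(c)R(\sigma)$. By the Morse lemma, it is a nonempty segment when $\sigma$ is long enough. Fix $m$ such that $R(\sigma)\neq\emptyset$ for every $m$-tile $\sigma$.

By (3), $\delta(gh^m)=\delta(g)$. Any segment between points of $Z$ can be cut at points of $Z$ into pieces that lie in plaques, and $\eta^+$ satisfies the ultrametric inequality. So $\delta(gh^m)$ is attained by a pair $x',y'$ in a single plaque $P\subset Y$. Let $t$ be the height of $P$, and put
$$R_P=\bigcup_{\tau\subset P\text{ a tile}}R(f^m\tau).$$

If two tiles share an edge $e$, the corresponding terms both contain the nonempty set $R(f^me)$. So $R_P$ is a subtree. It is invariant under the image of $\mathrm{Stab}(P)$ under $gh^m$.

By Lemma 3.2, this image contains a nontrivial element whose unique fixed point is $gh^mx'$. An elliptic element preserving a nonempty subtree fixes a point of it. Hence $gh^mx'\in R_P$, and likewise $gh^my'\in R_P$.

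It follows that $R_P$ contains an edge $e^*$ of $Y$ of height $t+\delta(g)$. Thus $e^*\subset R(\sigma)$ for some tile $\sigma=f^m\tau\subset Y$ of height $t$.

Now take any distinct $x,y\in Z$. By (3), for large $M$ the segment $[h^Mx,h^My]$ contains $l\sigma$ for some $l\in L$ with $t+u(l)=\eta^+(x,y)$. So $[gh^Mx,gh^My]$ contains $g(l)e^*$, whose height is $\eta^+(x,y)+\delta(g)$. This proves (4).

**Step 4: a deeper invariant sheet.** Let $s\in\{\alpha,\beta\}$. Apply (4) first to $s$ and then to $s^{-1}$. For any pair of distinct points in $Z$, some element
$$(s^{-1}h^{M'}s)\,h^M\in\langle W\rangle$$
increases $\eta^+$ of that pair by at least $\delta(s)+\delta(s^{-1})$. This can be repeated, so (1) forces $\delta(s)+\delta(s^{-1})\le0$. By the definition of $\delta$, it follows that
$$\eta^+(sx,sy)=\eta^+(x,y)+\delta(s)\quad\text{for all distinct }x,y\in Z.$$
By symmetry, $s$ also shifts $\eta^-$ by a constant. The two constants agree, because $s$ permutes the pairs in $Z$ and $\eta^+-\eta^-$ has minimum $0$.

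A *level* is a connected component of the union of the edges of $Y$ of one given height. Levels are unions of plaques, and $L$ permutes them transitively. Each level is a sheet, with stabilizer contained in $\ker u\le K_{j+1}$.

The sets $X\cap Y'$, for levels $Y'$ of height $t$, are exactly the maximal subsets of $Z$ with at least two points on which $\eta^+=\eta^-=t$. So $s$ permutes the sets $X\cap Y'$ as $Y'$ ranges over all levels.

Fix a level $Y'$. After composing with conjugations by suitable elements of $L$, our representatives of $a$ and $b$ preserve $X\cap Y'$. Thus $Y'$ is an invariant sheet with stabilizer in $K_{j+1}$. This contradicts the choice of $j$. ∎

## 5. Proof of Theorem A

The first lemma uses an ascending chain of conjugates, as in [KLN].

**Lemma 5.1.** There is a finite set $W_0\subset\Phi^{[n]}$ such that, whenever $a,b\in\mathcal I_n(3)$ do not commute, two elements of $W_0(a,b)$ do not commute.

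*Proof.* Put $c=[a,b]$. Let $A_j$ be generated by the conjugates of $c$ by words in $a,b$ of length at most $j$. We claim that $A_{2n}$ is nonabelian.

Otherwise, the rank bound in (Q2) gives $j<2n$ such that $A_j$ has finite index in $A_{j+1}$. Let $B$ be the set of elements of $\langle a,b\rangle$ having a nonzero power in $A_j$. Conjugation by $a^{\pm1}$ or $b^{\pm1}$ maps $A_j$ into $A_{j+1}$, and therefore preserves $B$. So $B$ contains all conjugates of $c$ in $\langle a,b\rangle$.

The elements of $B$ commute by (Q3). Hence $\langle a,b\rangle$ is metabelian. It is then virtually abelian by (Q2) and abelian by (Q3), a contradiction.

By (Q3), $a^q$ and $b^q$ do not commute. Applying the claim to them gives a noncommuting pair of words of bounded length from $\Phi^{[1]}$. Repeat this $n$ times. ∎

Call a word *short* if its length is bounded in terms of $n$ alone.

**Proposition 5.2.** Any noncommuting $a,b\in\mathcal I_n$ have a short free pair.

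*Proof.* We induct on $n$. For $n\le2$ the group $\mathcal I_n$ is trivial, so let $n\ge3$. Take $W_0$ from Lemma 5.1. Start with the invariant free factor system $\mathcal F=\emptyset$.

Suppose that $\mathcal F$ is not sporadic. If $\langle W_0(a,b)\rangle$ preserves no larger proper system, then (Q4) and Theorem 4.1 give a short free pair. Otherwise, replace $\mathcal F$ by such a larger system, and replace $a,b$ by a noncommuting pair in $W_0(a,b)$. This replacement occurs at most $2n$ times. We may therefore assume that $\mathcal F$ is sporadic.

Since $a,b$ act trivially on homology, they fix each $[A]\in\mathcal F$. Their restrictions to $\mathrm{Out}(A)$ act trivially on $H_1(A)$. If the restrictions to some $A$ do not commute, induction gives a short free pair in $\mathrm{Out}(A)$. The same words in $a,b$ then form a free pair.

Otherwise $W_0(a,b)$ lies in the subgroup $K\le\mathcal I_n$ of elements that preserve $\mathcal F$ and restrict trivially to each $\mathrm{Out}(A)$. We use the standard description of stabilizers of one-edge free splittings [Le].

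* If $F=A*B$ and $\mathcal F=\{[A],[B]\}$, each element of $K$ has a unique representative preserving $A$ and $B$. So $K$ embeds in $\mathrm{Inn}(A)\times\mathrm{Inn}(B)$.
* If $F=A*\langle t\rangle$ and $\mathcal F=\{[A]\}$, each element of $K$ has a unique representative that is the identity on $A$. It sends $t$ to $v^{-1}tw$ with $v,w\in A$. So $K$ embeds in $A\times A$.

Two noncommuting elements in a product of free groups have noncommuting projections to one factor, and so they form a free pair. Lemma 5.1 finishes the proof. ∎

*Proof of Theorem A.* Let $G=\langle S\rangle\le\mathrm{Out}(F)$ be a group that is not virtually abelian. The subgroup $G\cap\mathcal I_n(3)$ has index at most $|GL_n(\mathbb Z/3)|$ in $G$. By Schreier's lemma it is generated by short words in $S\cup S^{-1}$. Two of these, $a$ and $b$, do not commute.

Let $Q$ be the image of $\langle a,b\rangle$ in $GL_n(\mathbb Z)$. If $Q$ is not virtually solvable, (Q1) gives a short free pair in $Q$, and this pair lifts to $G$.

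If $Q$ is virtually solvable, its closure in $GL_n(\mathbb Z_3)$ is a pro-$3$ group with an open normal solvable subgroup. So $Q$ is solvable. By Zassenhaus's theorem its derived length is bounded in terms of $n$. A bounded number of applications of Lemma 5.1 therefore gives two short noncommuting elements of $\mathcal I_n$. Proposition 5.2 applies to them.

Finally, $\mathrm{Aut}(F_n)$ embeds in $\mathrm{Out}(F_{n+1})$, which gives the statement for $\mathrm{Aut}(F_n)$. ∎

## References

[AAS] J. Anderson, J. Aramayona, K. Shackleton, *Uniformly exponential growth and mapping class groups of surfaces*, arXiv:math/0508321.

[AMS] H. Abels, G. Margulis, G. Soifer, *Semigroups containing proximal linear maps*, Israel J. Math. 91 (1995).

[Be] E. Bering IV, *Uniform independence for Dehn twist automorphisms of a free group*, Proc. London Math. Soc. 118 (2019).

[BFH1] M. Bestvina, M. Feighn, M. Handel, *The Tits alternative for Out(F_n)*, I and II, Ann. of Math. 151 (2000) and 161 (2005).

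[BFH2] M. Bestvina, M. Feighn, M. Handel, *Solvable subgroups of Out(F_n) are virtually abelian*, Geom. Dedicata 104 (2004).

[BFH3] M. Bestvina, M. Feighn, M. Handel, *Laminations, trees, and irreducible automorphisms of free groups*, Geom. Funct. Anal. 7 (1997).

[BG] E. Breuillard, T. Gelander, *Uniform independence in linear groups*, Invent. Math. 173 (2008).

[Br] E. Breuillard, *A strong Tits alternative*, arXiv:0804.1395.

[CV] M. Culler, K. Vogtmann, *Moduli of graphs and automorphisms of free groups*, Invent. Math. 84 (1986).

[De] R. Detcherry, *The Andersen–Masbaum–Ueno conjecture for the derived subgroup of the Johnson kernel*, arXiv:2603.29397.

[DK] R. Detcherry, E. Kalfagianni, *Ivanov's finite-index Frattini conjecture for subgroups of mapping class groups*, arXiv:2610.01734.

[EMO] A. Eskin, S. Mozes, H. Oh, *On uniform exponential growth for linear groups*, Invent. Math. 160 (2005).

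[FH] M. Feighn, M. Handel, *The recognition theorem for Out(F_n)*, Groups Geom. Dyn. 5 (2011).

[FP] E. Formanek, C. Procesi, *The automorphism group of a free group is not linear*, J. Algebra 149 (1992).

[Fu] H. Furstenberg, *Noncommuting random products*, Trans. Amer. Math. Soc. 108 (1963).

[Gue] Y. Guerch, *Roots of outer automorphisms of free groups and centralizers of abelian subgroups of Out(F_N)*, arXiv:2212.07674.

[Gui] V. Guirardel, *Limit groups and groups acting freely on ℝⁿ-trees*, Geom. Topol. 8 (2004).

[Ha] A. Hadari, *Homological eigenvalues of lifts of pseudo-Anosov mapping classes to finite covers*, Geom. Topol. 24 (2020).

[HM] M. Handel, L. Mosher, *Subgroup decomposition in Out(F_n)*, Mem. Amer. Math. Soc. 264 (2020). Numbering follows arXiv:1302.2681 (Introduction) and arXiv:1306.4712 (Part III).

[KLN] R. Kropholler, R. A. Lyman, T. Ng, *Extensions of hyperbolic groups have locally uniform exponential growth*, arXiv:2012.14880.

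[Le] G. Levitt, *Automorphisms of hyperbolic groups and graphs of groups*, Geom. Dedicata 114 (2005).

[Ma] J. Mangahas, *Uniform uniform exponential growth of subgroups of the mapping class group*, Geom. Funct. Anal. 19 (2010).

[SS] R. Sauer, E. Schesler, *Non-uniform exponential growth and the decay of growth rates in growing dimensions*, arXiv:2605.30163.
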